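\documentclass{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathsf G}
\newcommand{\dm}{\mathsf d}
\newcommand{\ep}{\epsilon}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Spherical Coulomb gases without rotational symmetry]{Complete free energy expansions for spherical Coulomb gases with point charges and conical singularities}
\author{Claude}
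\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand to all orders the free energies of the determinantal and Pfaffian Coulomb gases on the sphere, with no rotational symmetry. The background measure may have finitely many conical singularities. Finitely many point charges, of any strength for which the partition function is finite, may be inserted anywhere, including on the mirror circle of the Pfaffian gas. All terms through the constant are explicit. For a smooth positive background the remainder has an expansion in integer powers of $1/N$.
\end{abstract}
\maketitle

\section{Introduction and main results}

The logarithmic and constant terms in the free energy of a two-dimensional Coulomb gas are expected to detect the topology and the conformal geometry of the system \cite{JMP94,ZW06}. At general temperature, the terms down to order $N$ were found in \cite{LS17}. For determinantal gases the finer terms are now understood in regular situations: see \cite{Kl14,KMMW17,SY25,Bo25} for closed surfaces with smooth data, and \cite{BHWY26} for an expansion to all orders in the plane. Nonnegative point charges in a planar bulk were treated up to a vanishing error in \cite{BDHK25}, following \cite{WW19}. Conical singularities have been studied in solvable geometries \cite{Kl17,By25} and by field-theoretic methods \cite{CW17}.

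For Pfaffian gases, the expansions through the constant term in \cite{BKS23,BP24,BKSY25} rely on rotational symmetry, which makes the partition function a product of one-dimensional integrals. The work closest to this paper is that of Byun, Kang, Seo and Yang \cite{BKSY25}. They take a rotation-invariant, nowhere vanishing background on the sphere and two nonnegative charges at the poles. They obtain both free energies with an error $O(N^{-1/12}(\log N)^d)$.

We remove the rotational symmetry and the restrictions on the number, position and sign of the charges. We allow the background to vanish or blow up at isolated points, and we replace the error term by a complete expansion. The main new case is the Pfaffian one, where the Gram form is indefinite and its kernel does not decay along the real axis.

\subsection{Spherical Coulomb gases and background measures}
Identify the sphere with $\C\cup\{\infty\}$. Put $dA=d^2z/\pi$ and $\Delta=\partial\db$, and let $\ddc f=\Delta f\,dA$, which is independent of the coordinate. The normalised area, chordal distance and mean-zero Green function are
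\[
\omega=\frac{dA}{(1+|z|^2)^2},\qquad [z,w]^2=\frac{|z-w|^2}{(1+|z|^2)(1+|w|^2)},\qquad \G(z,w)=1+\log[z,w]^2 .
\]
Thus $\ddc\G(\cdot,w)=\delta_w-\omega$. We write $\G\lambda=\int\G(\cdot,w)\,d\lambda(w)$ and $E(\lambda,\lambda')=\int\G\lambda\,d\lambda'$. The \emph{mirror} is the circle $\R\cup\{\infty\}$, and \emph{even} means invariant under $z\mapsto\bar z$. Set
\[
\sigma(z)=\frac{2\im z}{1+|z|^2},\qquad \ell=1+\log|\sigma| .
\]

\begin{defi}[\textbf{Background measure and charges}]\label{def}
Let $a_j$ be finitely many distinct points, and let $b_j>0$ and $c_j\in\R$. Let $\mu=\rho\,\omega$ be a probability measure whose density is smooth and positive away from the $a_j$. After a rotation taking $a_j$ to $0$, we assume that near $0$
\[
\rho(re^{i\vartheta})=r^{2b_j-2}H_j(\vartheta,r,r^{2b_j}).
\]
Here $H_j$ is smooth and positive on $(\R/2\pi\mathbb Z)\times[0,\delta)^2$, and $\rho_j:=H_j(\vartheta,0,0)$ does not depend on $\vartheta$. In addition:
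\begin{itemize}
\item In the determinantal case, $c_j>-1$.
\item In the Pfaffian case, $\mu$ and the family $(a_j,b_j,c_j)$ are invariant under $z\mapsto\bar z$. Moreover $c_j>-1$ if $a_j$ is on the mirror, and $c_j>-1/2$ otherwise.
\end{itemize}
\end{defi}

With $n=N+1+\sum_jc_j$ and $W=\exp\big(-n\G\mu+\sum_jc_j\G(\cdot,a_j)\big)$, define
\begin{align*}
Z_N^\C&=\int\prod_{i<k}[z_i,z_k]^2\prod_{k=1}^NW(z_k)\,d\omega(z_k),\\
Z_N^\HH&=\int\prod_{i<k}[z_i,z_k]^2[z_i,\bar z_k]^2\prod_{k=1}^N[z_k,\bar z_k]^2W(z_k)^2\,d\omega(z_k).
\end{align*}
The bounds on the $c_j$ are exactly the conditions for these integrals to converge. A superscript $\circ$ denotes the round case $W=1$. Its partition functions are products of factorials, so their logarithms have complete expansions. These begin as follows \cite{BKSY25}:
\begin{align*}
\log Z_N^{\C,\circ}&=-\tfrac12N^2+\tfrac12N\log N+\big(\tfrac12\log2\pi-1\big)N+\tfrac13\log N\\
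&\quad+\tfrac12\log2\pi-\tfrac1{12}+2\zeta'(-1)+O(N^{-1}),\\
\log Z_N^{\HH,\circ}&=-N^2+\tfrac12N\log N+\big(\tfrac12\log4\pi-2\big)N+\tfrac5{12}\log N\\
&\quad+\tfrac12\log2\pi-\tfrac{13}{24}+\tfrac5{12}\log2+\zeta'(-1)+O(N^{-1}).
\end{align*}

\subsection{Main results}
Let $h=\log\rho$, $\beta_j=b_j-1$ and $h_0=h-\sum_j\beta_j\G(\cdot,a_j)$. The function $h_0$ is continuous, and $\ddc h_0$ has a density in $L^p$ for some $p>1$. For $m>0$, define the microscopic radius at $a_j$ by
\[
r_j=\big(b_j^2/(m\rho_j)\big)^{1/(2b_j)}.
\]
We use it to regularise the values that would be infinite. Put $g_{ij}=\G(a_i,a_j)$ for $i\ne j$, and $g_{jj}=1+2\log r_j$. Put $\ell_j=\ell(a_j)$ off the mirror, and $\ell_j=1+\log r_j$ on it. For $\gamma=(\gamma_j)$, let
\begin{align*}
\mathcal F(m,\gamma)&=-\frac{m^2}2E(\mu,\mu)+m\sum_j\gamma_j\G\mu(a_j)-\frac m2\int h\,d\mu\\
&\quad+\sum_{i,j}\Big(-\frac{\gamma_i\gamma_j}2+\frac{\beta_i\gamma_j}2-\frac{\beta_i\beta_j}{12}\Big)g_{ij}+\sum_j\Big(\frac{\gamma_j}2-\frac{\beta_j}6\Big)h_0(a_j)\\
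&\quad+\frac1{12}\int|\partial h_0|^2dA+\Big(\frac13+\frac16\sum_j\beta_j\Big)\int h_0\,d\omega,\\
\mathcal M(m,\gamma)&=m\int\ell\,d\mu+\sum_j\Big(\frac{\beta_j}2-\gamma_j\Big)\ell_j+\frac12\int\ell\,\ddc h_0+\frac12\int h_0\,d\omega .
\end{align*}
The local constants come from the analytically continued Barnes double zeta function:
\begin{gather*}
\Upsilon(b,x)=\frac{\partial}{\partial s}\Big|_{s=0}\sum_{i,k\ge0}\Big(k+\frac{i+x}b\Big)^{-s},\\
\mathcal C_0(b,\gamma)=\Upsilon(b,1+\gamma)-\Upsilon(1,1)+\tfrac{b-1}8-\tfrac\gamma2+\tfrac16\log b,\\
\mathcal C_1(b,\gamma)=2\Upsilon(\tfrac b2,1+\tfrac\gamma2)-2\Upsilon(\tfrac12,1)+\tfrac{b-1}8-\tfrac\gamma2+\tfrac16\log b .
\end{gather*}
Finally, let $\mathcal E$ consist of the positive integers and the positive numbers $k+l/(2b_j)$, where $k,l\ge0$ are integers.

\begin{thm}[\textbf{Complete expansion for the determinantal gas}]\label{thmC}
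Under Definition~\ref{def},
\[
\log Z_N^\C=\log Z_N^{\C,\circ}+\mathcal F(n,c)+\sum_j\mathcal C_0(b_j,c_j)+\mathcal R_N .
\]
There are constants $A_\alpha,B_\alpha$, with $B_\alpha=0$ unless $\alpha$ is an integer, such that for every $L>0$
\begin{equation}\label{rem}
\mathcal R_N=\sum_{\alpha\in\mathcal E,\ \alpha\le L}(A_\alpha+B_\alpha\log N)N^{-\alpha}+O(N^{-L}).
\end{equation}
If $H_j$ is a smooth function of $(z,|z|^{2b_j})$, only even $l$ are needed for that $j$. If $\rho$ is smooth and positive on the whole sphere, then all $B_\alpha$ vanish and only integers $\alpha$ occur.
\end{thm}

\begin{thm}[\textbf{Complete expansion for the Pfaffian gas}]\label{thmH}
Under Definition~\ref{def}, let $\ep_j=1$ if $a_j$ is on the mirror and $\ep_j=0$ otherwise. Then
\[
\log Z_N^\HH=\log Z_N^{\HH,\circ}+\frac12\Big(\mathcal F(2n,2c)+\mathcal M(2n,2c)+\sum_j\mathcal C_{\ep_j}(b_j,2c_j)\Big)+\mathcal R_N ,
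\]
where $\mathcal R_N$ has all the properties stated in Theorem~\ref{thmC}.
\end{thm}

For $b_j=1$ the constants reduce to the Barnes $G$-function.

\begin{cor}\label{cor}
Let $\rho$ be smooth and positive. Up to asymptotic series in $N^{-1},N^{-2},\dots$, we have
\begin{align*}
\log\frac{Z_N^\C}{Z_N^{\C,\circ}}&=-\frac{n^2}2E(\mu,\mu)+n\sum_jc_j\G\mu(a_j)-\frac n2\int h\,d\mu-\sum_{i<j}c_ic_j\G(a_i,a_j)\\
&\quad+\frac1{12}\int|\partial h|^2dA+\frac13\int h\,d\omega\\
&\quad+\sum_j\Big(\frac{c_j^2}2\log\frac ne+\frac{c_j^2+c_j}2h(a_j)+\frac{c_j}2\log\frac{2\pi}e-\log G(1+c_j)\Big),\\
\log\frac{Z_N^\HH}{Z_N^{\HH,\circ}}&=-n^2E(\mu,\mu)+2n\sum_jc_j\G\mu(a_j)+n\int\Big(\ell-\frac h2\Big)d\mu-2\sum_{i<j}c_ic_j\G(a_i,a_j)\\
&\quad+\frac1{24}\int|\partial h|^2dA+\frac5{12}\int h\,d\omega+\frac14\int\ell\,\ddc h+\sum_j\Big(\Theta_j-c_j^2-\frac32c_j\Big).
\end{align*}
Here, writing $c=c_j$ and $a=a_j$, on and off the mirror respectively,
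\begin{align*}
\Theta_j&=(c^2+\tfrac c2)\log n+(c^2+c)h(a)+c\log2\pi-\log\frac{G(c+1)G(c+\frac32)}{G(\frac32)},\\
\Theta_j&=c^2\log2n+(c^2+\tfrac c2)h(a)-c\log|\sigma(a)|+\tfrac c2\log2\pi-\tfrac12\log G(1+2c).
\end{align*}
\end{cor}

\begin{rem}
In the last line, the resulting error $O(1/N)$ is the natural one. Already $\log Z_N^{\C,\circ}$ contains the term $1/(12N)$, so this order cannot be improved for the explicit expansion through the constant.
\end{rem}

\begin{rem}
The proof of existence of the expansion, in Subsection~\ref{ss:exist}, does not use that $H_j(\vartheta,0,0)$ is constant; one takes $\rho_j$ to be its mean. For an arbitrary positive angular profile, $\log(Z_N/Z_N^\circ)$ is therefore a linear combination of $N^2,N,\log N,1$ plus a remainder \eqref{rem}. This covers every smooth density whose zeros are nondegenerate minima. We do not evaluate the constant in that case. Growing charges, densities vanishing on curves and other temperatures are not treated.
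\end{rem}

\begin{ex}
The setting of \cite{BKSY25} is the case of radial $\rho$, with $b_j=1$ and charges $c,\alpha$ at $0,\infty$. Both points lie on the mirror. The planar partition functions of that paper are $e^{\lambda}Z_N^\C$ and $e^{2\lambda}Z_N^\HH$, where $\lambda=N(n\G\mu(\infty)-c-\alpha)$. Their hypotheses allow odd powers of $1/|z|$ at infinity, in which case \eqref{rem} gives the error $O(N^{-1/2})$. If the density is smooth on the sphere, the error is $O(N^{-1})$.
\end{ex}

\subsection*{Plan of the paper}
Section~\ref{s2} writes the partition functions as Gram determinants, proves polynomial bounds and outlines the argument. Section~\ref{s3} shows that the one-point function is local, and expands it where the weight is smooth. Section~\ref{s4} proves the main results.

\section{Preliminaries and outline of the proof}\label{s2}

\subsection{Partition functions and Gram determinants}
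A \emph{system} consists of a type $\ep\in\{0,1\}$, a dimension $\dm$, a real function $V$ on the sphere with $\ddc V\ge-\omega$, and a function $\Psi\ge0$. If $\ep=1$, we require $\dm$ to be an even integer and $V,\Psi$ to be even. Put
\[
\varphi=\dm V+(\dm+1)\log(1+|z|^2),\qquad d\nu=\sigma^\ep\Psi e^{-\varphi}dA,\qquad B(u,v)=\int u\bar v\,d\nu .
\]
For $\ep=1$ the measure $\nu$ is odd, and integrands are always replaced by their odd parts. This matters only for convergence at negative charges on the mirror.

Let $\mathcal P$ be the space of polynomials of degree less than $\dm$, and let
\[
D=\big|\det(B(z^i,z^k))_{0\le i,k<\dm}\big|.
\]
The Andr\'eief and de Bruijn formulas (see \cite{Kan02,BF24}) express $D$, or $D^{1/2}$ if $\ep=1$, as a multiple integral with a positive integrand. For the two gases take $\ep=0$ and $\ep=1$ respectively, and set
\[
\dm=(1+\ep)N,\quad m=(1+\ep)n,\quad \gamma_j=(1+\ep)c_j,\quad\text{so that}\quad m=\dm+1+\ep+\sum_j\gamma_j .
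\]
With
\begin{equation}\label{VU}
V=\G\mu,\qquad U=\sum_j\gamma_j\G(\cdot,a_j),\qquad\Psi=e^{(\dm-m)V+U},
\end{equation}
we have $Z_N^\C=N!\,D$ and $Z_N^\HH=N!\,2^ND^{1/2}$. Both theorems are thus statements about $\log(D/D^\circ)$.

Let $K$ be the reproducing kernel, so that $B(p,K(\cdot,w))=p(w)$ for $p\in\mathcal P$. Write $\langle f\rangle=\int f(z)K(z,z)\,d\nu(z)$. If the logarithm of the weight varies with derivative $f$, then $\log D$ varies with derivative $\langle f\rangle$. For $\ep=1$ the Gram matrix is antisymmetric, so
\begin{equation}\label{anti}
K(z,\bar w)=-K(w,\bar z).
\end{equation}

A system is \emph{admissible}, with constant $C_0$, if $V$ has $C^{1/C_0}$ norm at most $C_0$ and
\[
\int\sigma^{2\ep}\Psi\,d\omega+\int\Psi^{-1/C_0}d\omega\le\dm^{C_0}.
\]
Let $|u|_*^2=|u|^2e^{-\varphi}(1+|z|^2)^2$ and $\|u\|^2=\int|u|_*^2\,d\omega$. Let $P$ be the corresponding orthogonal projection onto $\mathcal P$. Let $\|u\|_{C^1}$ be the supremum of $(|u|+|\nabla u|)e^{-\varphi/2}$ over $|z|\le2$ and over the same disc in the chart $1/z$. Here $u$ transforms as a section of $\mathcal O(\dm-1)$. Rotations of the sphere act unitarily for $\|\cdot\|$. Below, $C$ depends only on $C_0$ and may change from line to line.

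\begin{lem}\label{apriori}
For an admissible system the following hold.
\begin{enumerate}
\item[(a)] For $p\in\mathcal P$, $\|p\|_{C^1}^2\le\dm^C\min\big(\|p\|^2,\int|p|_*^2\sigma^{2\ep}\Psi\,d\omega\big)$.
\item[(b)] $|B(u,v)|\le\dm^C\|u\|_{C^1}\|v\|_{C^1}$.
\item[(c)] $\|F-PF\|_{C^1}\le\dm^C\|\db F\|_{C^1}$ for smooth $F$ supported in $|z|\le3$.
\item[(d)] In an orthonormal basis of $\mathcal P$, the inverse of the matrix of $B$ has norm at most $\dm^C$.
\end{enumerate}
\end{lem}

\begin{proof}
On discs of radius $\dm^{-C}$ the oscillation of $\varphi$ is bounded. For any weight $w$ and $0<s<2$, subharmonicity and H\"older's inequality give, with averages over a disc centred at $z_0$,
\begin{equation}\label{submean}
|p(z_0)|^s\le\big(\operatorname{avg}|p|^2w\big)^{s/2}\big(\operatorname{avg}w^{-s/(2-s)}\big)^{1-s/2}.
\end{equation}
Take $s$ small and $w=1$ or $w=\sigma^{2\ep}\Psi$. Together with Cauchy's estimates, this proves (a).

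Part (b) is immediate for $\ep=0$. For $\ep=1$, the odd part of $u\bar v$ is at most $\dm^C|\sigma|\,\|u\|_{C^1}\|v\|_{C^1}$ in the pointwise norm. This follows from the mean value theorem where $|\sigma|\le\dm^{-C}$, and is trivial elsewhere.

For (c) we use H\"ormander's estimate \cite[Theorem 4.2.6]{Ho94}: if $\varphi_0$ is subharmonic, the equation $\db u=f$ has a solution with
\[
\int|u|^2e^{-\varphi_0}(1+|z|^2)^{-1}dA\le\int|f|^2e^{-\varphi_0}(1+|z|^2)\,dA .
\]
Take $\varphi_0=\varphi-\log(1+|z|^2)$ and $f=\db F$. Entire functions of finite norm lie in $\mathcal P$, so $\|F-PF\|\le C\|\db F\|_{C^1}$. The Cauchy--Pompeiu formula on the small discs gives (c).

For $\ep=0$, (d) follows from (a). Let $\ep=1$. In a real orthonormal basis the matrix of $iB$ is real, so it suffices to bound $B(\cdot,p)$ from below for real $p$. Since $\dm-1$ is odd, $p$ has a zero on the mirror, possibly at infinity. A rotation preserving $\sigma$ moves this zero to infinity. Then $zp\in\mathcal P$, and by (a)
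\[
\im B(zp,p)=\frac12\int\big(|p|_*^2+|zp|_*^2\big)\sigma^2\Psi\,d\omega\ge\dm^{-C}\|p\|\,\|zp\| .\qedhere
\]
\end{proof}

\subsection{Patches}
Rotate the sphere and put $\zeta=z/t$ and $y=\im\zeta$, where $0<t\le1$. A \emph{patch} with data $(\ep',M,q,\psi)$, where $\ep'\in\{0,\ep\}$, is a representation
\begin{equation}\label{patch}
d\nu=\pm|e(\zeta)|^2y^{\ep'}e^{-Mq(\zeta)+\psi(\zeta)}dA(\zeta),\qquad|\zeta|<3,
\end{equation}
with $e$ holomorphic and zero-free. If $\ep'=1$, the rotation must commute with the reflection, $q$ and $\psi$ must be even, and $e$ must be real on $\R$. We also require that $M^{1/C_0}\le\dm\le M^{C_0}$, that $q$ has $C^{1/C_0}$ norm at most $C_0$, and that
\[
t,\quad\Psi e^{-\psi},\quad|\sigma|^\ep|y|^{-\ep'}\ \in\ [M^{-C_0},M^{C_0}].
\]
In a patch we replace $p$ by $ep$, and absorb $e$ and the sign into $B$ and $K$. This does not change $\langle f\rangle$. The harmonic function $\log|e|$ is $O(M^C)$, hence so are its derivatives on compact subsets. Thus Lemma~\ref{apriori} applies in the patch, with weight $e^{-Mq/2}$ and losses $M^C$.

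A holomorphic function $u$ on the patch is \emph{tempered} if $|u|e^{-Mq/2}=O(M^C)$ on compact subsets. It is \emph{negligible} on a set if this quantity is $O(M^{-L})$ there for every $L$. By Lemma~\ref{apriori}, $K(\cdot,\xi)e^{-Mq(\xi)/2}$ is tempered. The patch is \emph{regular} on an open set if there $\varrho:=\Delta q\ge1/C_0$ and $q,\psi$ are bounded in $C^\infty$. All estimates below are uniform in these bounds.

\subsection{Outline}
We first prove that $\langle f\rangle$ is determined, to all orders, by the weight near $\supp f$, however singular the weight is there. We then expand $\langle f\rangle$ in regular patches. Finally, we smooth each singularity at a variable scale. The change of $\log D$ with the scale is given by the regular expansion. The last step, at an almost microscopic scale, is a perturbation of a homogeneous model. The local constants are read off from one solvable example.

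Several ingredients adapt known ideas. The operators of Subsection~\ref{ss:ops} are a local form of the Berezin--Toeplitz calculus (see \cite{MM12}), and they act as higher-order versions of the Ward identities in \cite{AHM15}. Lemma~\ref{unique} is a positive commutator estimate in the spirit of \cite{Mo81}. Removing singularities and comparing with a solvable model is also the strategy of \cite{BDHK25}. The matching of scales resembles the singular asymptotics of \cite{BS85}.

\section{Asymptotic analysis of the kernels}\label{s3}

\subsection{Almost holomorphic differential operators}\label{ss:ops}
Put $\hbar=1/M$, $q_\zeta=\partial q$ and $X=\varrho^{-1}\db$. Let $g$ be smooth and compactly supported in a patch which is regular near $\supp\nabla g$. Fix $J\ge2$. For holomorphic $v$, define
\[
\Pi_kv=\sum_{i=0}^k\binom ki(-q_\zeta)^{k-i}(\hbar\partial)^iv,\qquad L_gv=\sum_{k=0}^J\frac{X^kg}{k!}\,\Pi_kv .
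\]
We call a quantity \emph{small} if it is $O_J(M^{C-J/2})$, with $C$ independent of $J$.

\begin{lem}\label{ops}
If $v$ is tempered, then $\|L_gv-PL_gv\|_{C^1}$ is small. If $a$ is smooth near $\supp\nabla g$ and $u,v$ are holomorphic, then
\begin{equation}\label{ibp}
\int(L_gv)\,\bar u\,a\,e^{-Mq}dA=\int v\bar u\,(a\star g)\,e^{-Mq}dA ,
\end{equation}
where $a\star g$ is a polynomial in $\hbar$ whose coefficients are bidifferential expressions in $a,g$. Moreover
\begin{equation}\label{star}
a\star g=ag+\hbar\Big(-\partial(aXg)+\tfrac12(\partial q_\zeta)\,aX^2g\Big)+O(\hbar^2),
\end{equation}
and $a\star g-ag$ is supported in $\supp\nabla g$.
\end{lem}

\begin{proof}
Since $Xq_\zeta=1$, we have $X\Pi_kv=-k\Pi_{k-1}v$. The sum therefore telescopes:
\[
XL_gv=\frac{X^{J+1}g}{J!}\,\Pi_Jv .
\]
The value $\Pi_kv(\zeta_0)$ is $(\hbar\partial)^k$ of $e^{-Mq_\zeta(\zeta_0)(\zeta-\zeta_0)}v(\zeta)$ at $\zeta_0$. This function is $O(M^Ce^{Mq(\zeta_0)/2})$ for $|\zeta-\zeta_0|\le\hbar^{1/2}$. By Cauchy's estimate, $\Pi_kv=O(M^{C-k/2}e^{Mq/2})$. Also
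\[
\partial\Pi_kv=M\Pi_{k+1}v+Mq_\zeta\Pi_kv-k(\partial q_\zeta)\Pi_{k-1}v .
\]
Hence $\|\db L_gv\|_{C^1}$ is small, and Lemma~\ref{apriori}(c) gives the first claim.

Integration by parts gives \eqref{ibp}, with $a\star g=\sum_{k\le J}T_k(aX^kg)/k!$ and
\[
T_k=\sum_i\binom ki(q_\zeta-\hbar\partial)^i\circ(-q_\zeta)^{k-i}.
\]
These operators satisfy $T_0=1$ and $T_{k+1}=-\hbar\partial T_k+[q_\zeta,T_k]$. By induction, $T_k$ is a sum of terms $\hbar^ic(\zeta)\partial^l$ with $2i-l\ge k$. Since $T_1=-\hbar\partial$ and $T_2=\hbar^2\partial^2+\hbar(\partial q_\zeta)$, we obtain \eqref{star}.
\end{proof}

\subsection{Locality at singular points}
In this subsection the patch is regular on $2<|\zeta|<3$, and may be singular inside. Call a tempered function $u$ \emph{null} if $B(L_gv,u)$ is small for all $J$, all tempered $v$, and all $g$ as above that are constant near $|\zeta|\le2$.

\begin{lem}\label{unique}
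Let $u$ be null. If $\ep'=1$, assume also that $u(0)=0$. Then $u$ is negligible on $|\zeta|\le5/2$.
\end{lem}

\begin{proof}
Fix $5/2<R<R'<3$. Let $g$ be radial and nonincreasing, equal to $1$ on $|\zeta|\le R$, and supported in $|\zeta|<R'$. Write $S=\supp\nabla g$. Put $v=u$ if $\ep'=0$, and $v=u/\zeta$ if $\ep'=1$. In both cases $v$ is tempered. Set
\[
I(R)=\int_{|\zeta|<R}y^{2\ep'}|v|^2e^{-Mq+\psi}dA .
\]
We claim that
\begin{equation}\label{iter}
I(R)\le O(\hbar^{1/2})\,I(R')+\text{small}.
\end{equation}
Since $I(R')=O(M^C)$, iterating over nested radii, with $J$ large, makes $I(R)=O(M^{-L})$ for every $L$. Then \eqref{submean} finishes the proof.

For $\ep'=0$, \eqref{iter} follows at once from \eqref{ibp} and \eqref{star} with $a=e^\psi$.

For $\ep'=1$, take $a=ye^\psi$. By \eqref{ibp}, $\int|v|^2\bar\zeta\,(a\star g)e^{-Mq}dA$ is small. We have $\partial y=-i/2$ and $\bar\zeta\db g=rg'(r)/2$, where $r=|\zeta|$. So \eqref{star} gives
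\[
-\im\big(\bar\zeta\,(a\star g)\big)=e^\psi\Big(y^2g-\frac{\hbar\,rg'(r)}{4\varrho}+O(\hbar|y|+\hbar^2)\mathbf 1_S\Big).
\]
The second term is nonnegative and can be dropped. Since $\hbar|y|+\hbar^2\le2\hbar^{1/2}(y^2+\hbar)$, we get
\[
I(R)\le O(\hbar^{1/2})\int_S(y^2+\hbar)|v|^2e^{-Mq}dA+\text{small}.
\]
For $\zeta_0\in S$, apply \eqref{submean} with $w=y^2$ and $s=2/5$ to $e^{-Mq_\zeta(\zeta_0)(\zeta-\zeta_0)}v$, on the disc of radius $\hbar^{1/2}$. This yields
\[
|v(\zeta_0)|^2e^{-Mq(\zeta_0)}\le O(\hbar^{-2})\int_{|\zeta-\zeta_0|<\hbar^{1/2}}y^2|v|^2e^{-Mq}dA .
\]
Integrating over $\zeta_0\in S$ gives $\hbar\int_S|v|^2e^{-Mq}dA=O(I(R'))$. This proves \eqref{iter}.
\end{proof}

\begin{prop}\label{local}
Let two admissible systems, possibly of different types and dimensions, have patches with the same data, regular on $2<|\zeta|<3$. Suppose that $f$ is supported in $|\zeta|\le2$ and that $\int|f|y^{2\ep'}e^\psi dA\le M^{C_0}$. Then the two values of $\langle f\rangle$ differ by $O(M^{-L})$ for every $L$.
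\end{prop}

\begin{proof}
Let $K,K'$ be the two kernels. For $|\xi|\le5/2$ put
\[
u_\xi=\big(K(\cdot,\bar\xi)-K'(\cdot,\bar\xi)\big)e^{-Mq(\bar\xi)/2}.
\]
By Lemmas~\ref{apriori} and~\ref{ops}, each kernel reproduces $L_gv$ up to a small error. Hence $u_\xi$ is null. If $\ep'=0$, it is negligible by Lemma~\ref{unique}.

If $\ep'=1$, choose $\xi_0$ maximising $|u_\xi(0)|$. For each $\xi$ there is $\lambda$ with $|\lambda|\le1$ such that $u_\xi-\lambda u_{\xi_0}$ vanishes at $0$. This function is negligible by Lemma~\ref{unique}. By \eqref{anti}, $u_{\xi_0}(\xi_0)=0$, so $u_\xi$ is negligible at the point $\xi_0$, uniformly in $\xi$. Using \eqref{anti} again, $u_{\xi_0}$ is negligible. Hence every $u_\xi$ is negligible.

Cauchy's estimates give the same bounds for the first derivatives of $K-K'$. When $\ep'=1$, both kernels vanish on the diagonal over $\R$. Therefore $|K-K'|(\zeta,\zeta)e^{-Mq}=O(M^{-L}|y|^{\ep'})$ on $|\zeta|\le2$, and the claim follows.
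\end{proof}

\subsection{Expansion in regular patches}

\begin{prop}\label{smooth}
Suppose that a patch of an admissible system is regular on $|\zeta|<3$. Let $f\in C_c^\infty(|\zeta|<2)$, with $f$ even if $\ep'=1$. Then
\[
\langle f\rangle\sim\sum_{k\ge0}M^{1-k}R_k(f).
\]
The distributions $R_k$ depend only on $\ep'$ and, locally and smoothly, on $(q,\psi)$. With $\hat\psi=\psi+\ep'\log|y|$ and derivatives taken in the sense of distributions,
\begin{equation}\label{coef}
R_0=\varrho,\qquad R_1=\Delta\big(\tfrac12\log\varrho-\hat\psi\big),\qquad R_2=\Delta\Big(\varrho^{-1}\Delta\big(\tfrac16\log\varrho-\tfrac12\hat\psi\big)\Big).
\end{equation}
\end{prop}

One system can be described by many patches. By uniqueness of asymptotic expansions, the series is covariant under dilations. For the same reason it is unchanged by adding harmonic functions (even ones, if $\ep'=1$) to $q$ or $\psi$.

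\begin{proof}
\emph{Case $\ep'=0$.} We use peak sections, as in \cite{Ti90}. Move a given point to $0$ and change $e$ so that $q=\varrho_0|\zeta|^2+O(|\zeta|^3)$ and $\psi(0)=0$. For $w=M^{1/2}\zeta$ with $|w|\le M^{1/10}$,
\[
e^{-Mq+\psi}=e^{-\varrho_0|w|^2}\Big(1+\sum_{k=1}^J\hbar^{k/2}\varpi_k+O\big(\hbar^{J/2}(1+|w|)^{3J+3}\big)\Big),
\]
where $\varpi_k$ is a polynomial in $w,\bar w$ of parity $(-1)^k$. The Bergman projection $P_0$ for the weight $e^{-\varrho_0|w|^2}$ maps polynomials to polynomials and preserves parity. Define
\[
p_0=\varrho_0,\qquad p_k=-\sum_{i=1}^kP_0(\varpi_ip_{k-i}),\qquad F=M\chi(M^{-1/10}w)\sum_{k\le J}\hbar^{k/2}p_k(w),
\]
where $\chi$ is a radial cutoff. Expanding a tempered $u$ in its Taylor series shows that $B(u,F)-u(0)$ is small. Also $\db F$ is exponentially small, so $B(F,K(\cdot,0))-F(0)$ is small by Lemma~\ref{apriori}. Taking $u=K(\cdot,0)$ shows that $K(0,0)-F(0)$ is small. Odd $k$ do not contribute to $F(0)$. This proves the expansion, with coefficients that are universal expressions in the jets of $q,\psi$.

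Lu's theorem \cite{Lu00} gives these coefficients for $\psi=\log\varrho$. In dimension one it states that the Bergman function, relative to $\varrho\,dA$, is
\[
M+\frac s2+\frac{\Delta s}{3M\varrho}+O(M^{-2}),\qquad s=-\frac{\Delta\log\varrho}\varrho .
\]
The weight is unchanged under $(q,\psi)\mapsto(q+\hbar f,\psi+f)$. This determines the dependence on $\psi$ and gives \eqref{coef}.

\emph{Case $\ep'=1$.} Let $a=ye^\psi$, and let $g$ be real and even. The operation $F\mapsto\overline{F(\bar\zeta)}$ commutes with $\partial$ and $\db$, fixes $q$ and $g$, and changes the sign of $a$. So $\re(a\star g)$ is odd, and hence smoothly divisible by $a$. Thus
\[
\re(a\star g)=a\,(g+\hbar S_1g+\hbar^2S_2g+\cdots),
\]
where the $S_i$ preserve real even smooth functions and do not enlarge supports. For real $f$ we can therefore solve recursively for $g=f+\hbar g_1+\dots+\hbar^Jg_J$ with $\re(a\star g)=a(f+O(\hbar^{J+1}))$.

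Consider the endomorphism $A=PL_g$ of $\mathcal P$. We compute its trace in two ways. By Lemmas~\ref{apriori} and~\ref{ops},
\[
\operatorname{Tr}A=\int K(\zeta,\zeta)(a\star g)e^{-Mq}dA+\text{small},\qquad\text{so}\qquad\re\operatorname{Tr}A=\langle f\rangle+\text{small}.
\]
Next, for $\tau>3$, take the system of type $0$ with the same $\dm,V$ in which $\Psi$ is replaced by $\Psi\sigma(y+\tau)/y$ on the patch and by $1$ elsewhere. It is admissible. Its patch has $a$ replaced by $a+\tau e^\psi$, and it has the same operator $A$. Denote its averages by $\langle\cdot\rangle_\tau$. The same trace formula gives
\begin{equation}\label{shift}
\langle f\rangle=\Big\langle f+\frac{\tau f^*}{y+\tau}\Big\rangle_\tau+\text{small},\qquad f^*=e^{-\psi}\re(e^\psi\star g)-f=\sum_i\hbar^if_i^* .
\end{equation}
The first case, applied with $\psi+\log(y+\tau)$, now gives the expansion and its local, smooth dependence on the data.

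Let $R_k^\tau$ be the coefficients for this auxiliary system. For $k\le2$, \eqref{shift} says that
\[
R_k(f)=\int R_k^\tau f\,dA+\tau\sum_{i=0}^k\int\frac{R_i^\tau f_{k-i}^*}{y+\tau}\,dA .
\]
By the first case of \eqref{coef}, the $R_i^\tau$ are polynomials in $(y+\tau)^{-1}$ with smooth coefficients. So the identity extends analytically to $\tau\in\C\setminus[-3,3]$. Let $\tau\to0$ along the positive imaginary axis. For $F\in C_c^\infty$, integration by parts shows that $\int F(y+\tau)^{-l}dA$ stays bounded. Hence the second term tends to zero. The first term is affine in $\log(y+\tau)$, whose real part tends to $\log|y|$ in $L^1$. This proves \eqref{coef}.
\end{proof}

\section{Proof of main results}\label{s4}

\subsection{Smooth data}
Keep $m,\dm$ and $\Psi=e^{(\dm-m)V+U}$ as in \eqref{VU}, but now let $V,U$ be any smooth functions (even ones if $\ep=1$) with $\mu=\omega+\ddc V>0$. Put
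\[
h=\log\frac{d\mu}{d\omega},\qquad\eta_0=\Big(\sum_j\gamma_j\Big)\omega+\ddc U,\qquad\eta_\sigma=\omega+\ddc\ell,\qquad\eta=\eta_0+\ep\eta_\sigma .
\]
Thus $\G\eta_\sigma=\ell$, and $\eta_\sigma=\ddc\log|\im z|$ in the plane. Proposition~\ref{smooth} and a partition of unity give a complete expansion
\begin{align}\label{mean}
\langle f\rangle&=m\int f\,d\mu+\int f\,d\big(\tfrac12\ddc h-\omega-\eta\big)\notag\\
&\quad+\frac1m\int\frac{\ddc f}{\mu}\,d\big(\tfrac16\ddc h-\tfrac13\omega-\tfrac12\eta\big)+\cdots .
\end{align}
Define
\begin{align*}
\mathcal A&=-\frac{m^2}2E(\mu,\mu)+mE(\mu,\eta)-\frac m2\int h\,d\mu-\dm\int(mV-U)\,d\omega+\mathcal Q,\\
\mathcal Q&=-\frac12E(\eta_0,\eta_0)-\ep\int\ell\,d\eta_0+\frac12\int h\,d\eta-\frac1{12}\int h\,\ddc h+\frac13\int h\,d\omega .
\end{align*}
Along a path of smooth data, the derivative of $\log D$ is $\langle f\rangle$ with $f=-m\dot V+\dot U$. Up to a constant, $f$ equals $-m\G\dot\mu+\G\dot\eta_0$, and $\ddc\dot V=\dot h\,\mu$. Substituting into \eqref{mean} shows that the terms of order $m^2$, $m$ and $1$ add up to $\dot{\mathcal A}$. Integrate along the segment from $V=U=0$. We conclude that $\log(D/D^\circ)$ has a complete expansion in the powers $m^{2-k}$, and that
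\begin{equation}\label{smoothfree}
\log(D/D^\circ)=\mathcal A+O(1/m).
\end{equation}

\subsection{Existence of the complete expansion}\label{ss:exist}
We return to the data \eqref{VU}. Fix a small $\kappa>0$, depending only on the $b_j$.

\subsubsection*{Step 1: local models}
Fix a point $a_j$, rotate it to $0$, and write $b=b_j$, $\gamma=\gamma_j$. Let $\ep'=1$ if $\ep=1$ and $a_j$ is on the mirror, and $\ep'=0$ otherwise. Let $H(\vartheta,r,s)=H_j(\vartheta,r,s)/(1+r^2)^2$. For small $\theta=(\theta_1,\theta_2)$ put
\begin{gather*}
\varrho_\theta(\zeta)=\frac{b^2}{\rho_j}|\zeta|^{2b-2}H(\arg\zeta,\theta_1|\zeta|,\theta_2|\zeta|^{2b}),\qquad
q_\theta(\zeta)=\int_{|\xi|<4}\log|\zeta-\xi|^2\varrho_\theta(\xi)\,dA(\xi),\\
\psi_\theta=\gamma\log|\zeta|^2+\psi^0_\theta .
\end{gather*}
Here $\psi^0_\theta=0$, unless $\ep=1$ and $\ep'=0$. In that case $\psi^0_\theta(\zeta)$ is the value of $\log\big((1+|z|^2)\sigma/\sigma(a_j)\big)$ at the point with rotated coordinate $z=\theta_1\zeta$.

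Comparing Laplacians shows that $\zeta=z/t$ gives a patch with data $(\ep',M_t,q_{\theta(t)},\psi_{\theta(t)})$, where
\[
M_t=(t/r_j)^{2b},\qquad\theta(t)=(t,t^{2b}).
\]
This holds for $t\le t_0$ and $M_t\ge m^\kappa/2$, where $t_0$ is small and fixed.

Let $\chi$ be a radial cutoff supported in $|\zeta|<1$ and equal to $1$ on $|\zeta|\le1/2$. Let $\phi\ge0$ be a radial mollifier with small support. Put $\mathcal Sf=f+\chi\cdot(f*\phi-f)$. The difference $\mathcal Sf-f$ is supported in the unit disc and depends only on $\Delta f$. For small $\theta$, the function $\mathcal Sq_\theta$ is smooth and uniformly strictly subharmonic. Indeed, its Laplacian is $\varrho_\theta*\phi$ on $|\zeta|\le1/2$ and is close to $\varrho_\theta$ elsewhere. The choice of $\phi$ depends only on $\varrho_0$.

To \emph{smooth $a_j$ at scale $t$} is to apply $\mathcal S$ to $q_\theta$ and to $\log|\zeta|^2$ in the above patch. This adds functions supported in $|z|\le t$ to $V$ and $U$. For $\ep=1$, conjugate points are smoothed together, and each contributes its own term below. All these systems, and linear interpolations between their pairs $(V,U)$, are uniformly admissible. The reason is that the densities of $\omega+\ddc V$ are bounded in some $L^p$ with $p>1$.

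The derivative $t\partial_t$ of the logarithm of the weight is $M_tf_\theta+f'$. Here $f_\theta$ and $f'$ are smooth functions of $\zeta$ supported in $|\zeta|\le1$, and $f_\theta$ depends smoothly on $\theta$. So Proposition~\ref{smooth} gives, for every $K$,
\begin{equation}\label{flow}
t\partial_t\log D=\sum_{k<K}M_t^{2-k}s_k(\theta(t))+O(M_t^{2-K}),
\end{equation}
with smooth functions $s_k$. They do not depend on the scales used at the other points.

\subsubsection*{Step 2: a reference system}
For large real $M$, let $\dm'=2\lceil b16^bM\rceil$. Let $\mu_\theta$ be the probability measure which equals $(M/\dm')\varrho_\theta\,dA$ on $|\zeta|<4$, with its remaining mass spread uniformly over $4<|\zeta|<5$. Take the system of type $\ep'$ and dimension $\dm'$ with $V=\G\mu_\theta$, and with $\Psi=(1+|\zeta|^2)^{1+\ep'}e^{\psi_\theta}$ on $|\zeta|<3$ and $\Psi=1$ elsewhere. It is admissible and has a patch with data $(\ep',M,q_\theta,\psi_\theta)$.

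Let $Y(M,\theta)$ be its $\log D$ minus the $\log D$ of its smoothing at scale $1$. Each of the two is a multiple of the logarithm of a positive integral in $O(M)$ variables, plus a constant. The $\theta$-derivatives of the logarithm of the weight are uniformly $O(M)$. Hence
\begin{equation}\label{cum}
\text{the $\theta$-derivatives of $Y$ of order $l\ge1$ are }O(M^{2l}).
\end{equation}
Interpolate linearly between the smoothed and the unsmoothed logarithmic weights, and apply Proposition~\ref{local} along the path. It follows that undoing the smoothing at scale $t$ in the original system changes $\log D$ by $Y(M_t,\theta(t))$, up to $O(m^{-L})$ for every $L$.

Let $D_0$ be the determinant with all points smoothed at scale $t_0$. Fix $L$, and take $K$ with $\kappa(K-2)\ge L$. For any $M_j\in[m^\kappa/2,2m^\kappa]$, equal at conjugate points if $\ep=1$, we obtain
\begin{gather}
\log D=\log D_0+\sum_jI_j(m,M_j)+O(m^{-L}),\label{decomp}\\
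I_j(m,M)=Y(M,\theta(t_M))-\int_{t_M}^{t_0}\sum_{k<K}M_t^{2-k}s_k(\theta(t))\,\frac{dt}t,\qquad t_M=r_jM^{1/(2b)} .\notag
\end{gather}
In particular, $I_j(m,M)$ is independent of $M$ in this range, up to $O(m^{-L})$.

\subsubsection*{Step 3: matching}
Put $x=t^{2b}$ and $\varsigma=r_j^{2b}=b^2/(m\rho_j)$. Let $\alpha$ run over the numbers $k+l/(2b)$ with integers $k,l\ge0$. Take $L'>\max(K,2L)$. Taylor's formula and \eqref{cum} give
\[
s_k(\theta(t))=\sum_{\alpha<L'}s_{k,\alpha}x^\alpha+O(x^{L'}),\qquad Y(M,\theta(t))=\sum_{\alpha<L'}Y_\alpha(M)x^\alpha+O\big((xM^{C_1})^{L'}\big),
\]
where $C_1\ge2$ depends only on $b$. We choose $\kappa$ so small that $\varsigma M^{1+C_1}\le m^{-1/2}$.

Write the integral in $I_j$ as its finite part over $(0,t_0)$ minus its finite part over $(0,t_M)$. Since $t_M^{2b}=\varsigma M$, we get
\begin{equation}\label{match}
I_j(m,M)=\sum_{k<K}\varsigma^{k-2}\Big(A_k'+\frac{s_{k,k-2}}{2b}\log\varsigma\Big)+\sum_{\alpha<L'}\varsigma^\alpha C_\alpha(M)+O(m^{-L}).
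\end{equation}
Here the $A_k'$ are constants, $s_{k,k-2}=0$ for $k<2$, and the $C_\alpha(M)$ do not depend on $m$.

Let $M'\in[M,2M]$. For every allowed value of $m$ in $[M^{1/\kappa},2M^{1/\kappa}]$, Step 2 gives
\[
\sum_\alpha\varsigma^\alpha\big(C_\alpha(M)-C_\alpha(M')\big)=O(m^{-L}).
\]
These values of $m$ form an arithmetic progression of fixed step, and distinct powers are linearly independent on $[1,2]$. So each summand is $O(m^{-L})$, that is,
\[
C_\alpha(M)-C_\alpha(M')=O(M^{(\alpha-L)/\kappa}).
\]
We may assume that $L$ is not one of the $\alpha$. Sum over dyadic $M$. If $\alpha<L$, then $C_\alpha(M)$ has a limit, which it approaches at the rate $M^{(\alpha-L)/\kappa}$. If $\alpha>L$, then $C_\alpha(M)=O(M^{(\alpha-L)/\kappa})$.

Now take $M=m^\kappa$ in \eqref{match}, and use \eqref{decomp} and the expansion of $\log(D_0/D^\circ)$. This shows that $\log(D/D^\circ)$ is a linear combination of $m^2,m,\log m,1$ plus a remainder of the form \eqref{rem}. Since $m$ is an affine function of $N$, passing from $m$ to $N$ preserves that form.

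If $H_j$ is smooth in $(z,|z|^{2b})$, then $\theta_1$ may take either sign. The substitution $\zeta\mapsto-\zeta$ shows that $Y$ and the $s_k$ are even in $\theta_1$. So only even $l$ occur.

\subsubsection*{Step 4: absence of logarithms}
Suppose that $b=1$ and that $\rho$ is smooth at $a_j$. Then there is a single parameter $\theta=\theta_1$. Steps 1--3 remain valid if $\mathcal S$ is applied only to $\log|\zeta|^2$, and in this step we do so. We must show that $s_{k,k-2}$, the coefficient of $\theta^{2k-4}$ in $s_k$, vanishes for $k\ge3$.

Let $\chi_1$ be a radial cutoff supported in $|\zeta|<2$ and equal to $1$ on $|\zeta|\le3/2$. Start from the reference system with $\theta=0$. Add $\chi_1(q_\theta-q_0)$ to $q$, add $\chi_1\psi_\theta^0$ to $\psi$, and smooth the logarithm at scale $\lambda\in(0,1]$. By Proposition~\ref{smooth}, the change of $\log D$ from $(\lambda,\theta)=(1,0)$ has an expansion $\sum_kM^{2-k}F_k(\lambda,\theta)$. By covariance,
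\[
\lambda\partial_\lambda F_k=\lambda^{4-2k}s_k(\lambda\theta),\qquad\partial_\theta F_k=-R_k(\chi_1\partial_\theta q_\theta)+R_{k-1}(\chi_1\partial_\theta\psi_\theta^0).
\]
The smoothed logarithm is harmonic for $|\zeta|>\lambda$. There the $R_i$ agree with those for $\gamma=0$, which do not depend on $\lambda$. The difference is supported in $|\zeta|\le\lambda$. After dilation by $\lambda$, its contribution to $\partial_\theta F_k$ is an integer power of $\lambda$ times a function that is smooth on $0\le\lambda\le1$.

Thus $\partial_\theta F_k$ has a differentiable asymptotic Laurent expansion at $\lambda=0$. Applying $\lambda\partial_\lambda$ removes its constant term. But the constant term of $\partial_\theta\lambda\partial_\lambda F_k$ is $(2k-4)s_{k,k-2}\theta^{2k-5}$. Hence $s_{k,k-2}=0$.

\subsection{The terms through the constant}
Take $M=N^\kappa$, with $\kappa$ small, and smooth every $a_j$ at its scale $t=t_M$. Let a subscript $t$ denote the smoothed data. The three leading terms in \eqref{flow} are the three leading orders obtained from \eqref{mean}, so they add up to $t\partial_t\mathcal A$. By \eqref{smoothfree}, Step 2 and \eqref{cum},
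\begin{equation}\label{first}
\log(D/D^\circ)=\mathcal A_t+\sum_jY_j(M,0)+o(1).
\end{equation}
Call a quantity attached to $a_j$ \emph{universal} if it depends only on $(M,b_j,\gamma_j,\ep')$. Since $\varrho_0=b^2|\zeta|^{2b-2}$, the number $Y_j(M,0)$ is universal. We claim that
\begin{equation}\label{claim}
\mathcal A_t=\mathcal F(m,\gamma)+\ep\mathcal M(m,\gamma)+\sum_j(\text{universal})+o(1).
\end{equation}

Write $v=V_t-V$ and $u=U_t-U$. The terms of $\mathcal A$ other than $\mathcal Q$ are finite for the singular data, and there they equal the terms with a factor $m$ or $m^2$ in $\mathcal F+\ep\mathcal M$. Since $\eta$ has mass $m-\dm-1$, smoothing changes them by
\begin{align*}
&-\frac{m^2}2\int v\,d(\mu+\mu_t)+m\int v\,d\eta_t+m\int u\,d\mu-\frac m2\Big(\int h_t\,d\mu_t-\int h\,d\mu\Big)\\
&\qquad+m\int v\,d\omega+(\dm-m)\int u\,d\omega .
\end{align*}
The last two terms are $O(Mt^2)$. In each patch we have $mv=M(\mathcal Sq_\theta-q_\theta)$ and $m\mu=M\varrho_\theta\,dA$. The distribution $\eta_\sigma$ is dilation invariant at a mirror point and smooth at any other point. Additive constants in $h$ cancel, because $\mu$ and $\mu_t$ give the disc the same mass. So the contribution of $a_j$ to the first line is its value at $\theta=0$, which is universal, plus $O(M^2|\theta(t)|)=o(1)$.

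Now consider $\mathcal Q$. The measure $\eta_{0,t}$ is a sum of fixed smooth measures of masses $\gamma_j$, dilated to scale $t$ at $a_j$. Similarly,
\[
h_t=h_{0,t}+\sum_j\G\lambda_{j,t},
\]
where $\lambda_{j,t}$ is the dilate of $\ddc\log\Delta\mathcal S|\zeta|^{2b_j}$, a smooth compactly supported measure of mass $\beta_j$. Up to a constant $o(1)$, the difference $h_{0,t}-h_0$ is supported in the discs, where it equals
\[
\log\frac{\Delta\mathcal Sq_\theta}{\Delta\mathcal Sq_0}-\log\frac{\varrho_\theta}{\varrho_0}.
\]
This tends to $0$ uniformly. Its Laplacian in $z$ is $O(|z|^{\min(1,2b_j)-2})\mathbf 1_{|z|\le t}$, which tends to $0$ in $L^p$ for some $p>1$.

Expand $\mathcal Q$ bilinearly. Every pairing converges to its value for point masses, with two exceptions.
\begin{itemize}
\item The energy of two dilated measures at the same point is the product of their masses times $1+2\log t$, plus a universal constant and $o(1)$.
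\item At a mirror point, the integral of $\ell$ against a dilated measure is its mass times $1+\log t$, plus a universal constant and $o(1)$.
\end{itemize}
Since $\log t-\log r_j$ is universal, these pairings give $g_{jj}$ and $\ell_j$. The resulting expression is the remaining part of $\mathcal F+\ep\mathcal M$. This proves \eqref{claim}.

By \eqref{first} and \eqref{claim}, there are universal functions $\mathcal U_{\ep'}(M;b,\gamma)$ such that, for all sufficiently small $\kappa$,
\begin{equation}\label{univ}
\log(D/D^\circ)=\mathcal F+\ep\mathcal M+\sum_j\mathcal U_{\ep'}(N^\kappa;b_j,\gamma_j)+o(1).
\end{equation}

\subsection{Evaluation of the constants}
We apply \eqref{univ} to the spindle
\[
d\mu=\frac{b|z|^{2b-2}}{(1+|z|^{2b})^2}\,dA ,
\]
with equal charges $\gamma=(1+\ep)c$ at $0$ and $\infty$. Both points have $\ep'=\ep$ and $\rho_j=b$. Put $\beta=b-1$ and
\[
\Lambda=\int\log(1+|z|^2)\,d\mu=\frac1b\int\log(1+|z|^{2b})\,d\omega .
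\]
Direct computation gives $g_{12}=1$ and
\begin{gather*}
\G\mu=\tfrac1b\log(1+|z|^{2b})-\log(1+|z|^2)+1-\Lambda,\qquad h_0=\log b+2-2b\Lambda-2b\,\G\mu,\\
E(\mu,\mu)=1+\tfrac1b-2\Lambda,\qquad\G\mu(a_j)=\int\ell\,d\mu=1-\Lambda,\qquad\int h\,d\mu=\log b-2+2\Lambda .
\end{gather*}
Consequently $\mathcal F+\ep\mathcal M=\Xi-\beta/3$, where
\begin{align*}
\Xi&=-\frac{m^2}2\Big(1+\frac1b\Big)+\Lambda m\dm+(2\gamma+1+\ep)m-\frac m2\log b\\
&\quad+\frac1b\Big(\gamma^2-\beta\gamma+\frac{\beta^2}6+\ep\big(\gamma-\tfrac\beta2\big)\Big)\log\frac mb+\Big(\gamma+\frac13+\frac\ep2\Big)\log b-2\gamma^2-2\ep\gamma .
\end{align*}

On the other hand, the Gram matrix is diagonal for $\ep=0$, and tridiagonal with zero diagonal for $\ep=1$. Its entries are beta integrals. With $n=N+1+2c$, we find
\begin{gather*}
\log D=\dm(2\gamma-m+m\Lambda)+(1+\ep)\,T\Big(\frac b{1+\ep},c\Big)-\ep\,\dm\log2,\\
T(b,c)=2\sum_{k<N}\log\Gamma\Big(\frac{k+1+c}b\Big)-N\log\Gamma\Big(\frac nb\Big)-N\log b .
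\end{gather*}
Lerch's formula for the derivative of the Hurwitz zeta function gives
\begin{equation}\label{lerch}
\sum_{k<N}\log\Gamma\Big(\frac{k+x}b\Big)=\Upsilon(b,x)-\Upsilon(b,x+N)+\frac N2\log2\pi .
\end{equation}
Let $w=(x-\frac12)/b-\frac12$. The double zeta function equals
\[
\frac1{\Gamma(s)}\int_0^\infty\frac{t^{s-1}e^{-tw}}{4\sinh(t/2b)\sinh(t/2)}\,dt .
\]
Expanding the denominator at $t=0$ gives, as $x\to\infty$,
\begin{equation}\label{ups}
\Upsilon(b,x)=b\Big(\frac34w^2-\frac12w^2\log w\Big)+\frac{b+b^{-1}}{24}\log w+o(1).
\end{equation}
With Stirling's formula, it follows that
\begin{align*}
T(b,c)&=-\frac{n^2}{2b}+n-N\log b+\frac N2\log2\pi+\Big(\frac{c^2+c+1/6}b+\frac b6-\frac n2\Big)\log\frac nb\\
&\quad+2\Upsilon(b,1+c)-\frac b{12}+o(1).
\end{align*}
The round system is the case $b=1$, $c=0$, $\Lambda=1$, with the same $N$. Subtracting it, we obtain
\begin{align*}
\log\frac D{D^\circ}&=\Xi+2(1+\ep)\Big(\Upsilon\big(\tfrac b{1+\ep},1+c\big)-\Upsilon\big(\tfrac1{1+\ep},1\big)\Big)+\frac13\log b-\gamma-\frac\beta{12}+o(1)\\
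&=\mathcal F+\ep\mathcal M+2\,\mathcal C_\ep(b,\gamma)+o(1).
\end{align*}

\begin{proof}[Proof of Theorems~\ref{thmC} and~\ref{thmH}]
Choose $\kappa$ small enough for the given system and for the finitely many spindles with parameters $(\ep',b_j,\gamma_j)$. Comparing the last formula with \eqref{univ} shows that $\mathcal U_{\ep'}(N^\kappa;b_j,\gamma_j)\to\mathcal C_{\ep'}(b_j,\gamma_j)$. Now insert this into \eqref{univ} for the given system, and use
\[
\log(Z_N/Z_N^\circ)=\frac1{1+\ep}\log(D/D^\circ).
\]
This gives the stated formulas with $\mathcal R_N=o(1)$. By Subsection~\ref{ss:exist}, $\mathcal R_N$ then has the expansion \eqref{rem} and the additional properties claimed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Set $b_j=1$ in the theorems, and use
\begin{align*}
\Upsilon(1,1+c)-\Upsilon(1,1)&=\tfrac c2\log2\pi-\log G(1+c),\\
\Upsilon(\tfrac12,1+c)-\Upsilon(\tfrac12,1)&=c\log2\pi-(c^2+\tfrac c2)\log2-\log\frac{G(c+1)G(c+\frac32)}{G(\frac32)} .
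\end{align*}
In each identity, the difference of the two sides vanishes at $c=0$. It is $1$-periodic, by \eqref{lerch} and the duplication formula. By \eqref{ups} and the asymptotics of $G$, it is a combination of powers and logarithms of $c$ up to $o(1)$ as $c\to\infty$. Hence it is identically zero.
\end{proof}

\end{document}
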